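# Generic scattering for the defocusing cubic Schrödinger equation with a trapping potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a generic nonnegative potential on $\mathbb R^3$, every finite-energy solution of the defocusing cubic Schrödinger equation scatters. No repulsivity, convexity, symmetry or smallness is assumed, and stable trapping is allowed. Instead of seeking a virial multiplier adapted to the potential, we construct small perturbations of the potential that force localized solutions to radiate.

## 1. Introduction

We study
$$
i\partial_tu+\Delta u=Vu+|u|^2u,\qquad u(0)\in H^1(\mathbb R^3).\tag{1}
$$
A solution *scatters* if $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$ for some $u_\pm\in H^1$.

### Previous results

For $V=0$ all solutions scatter (Ginibre–Velo [GV]). The large-data results we know for $V\neq0$ rest on a sign condition on a derivative of $V$, or on the smallness of its failure.

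- Hong [H] proved scattering for (1) with short-range $V$ when the Kato norm of $(x\cdot\nabla V)_+$ is less than $8\pi$.
- Forcella and Visciglia [FV] treated steplike potentials that are repulsive in one direction.
- Lafontaine [L] treated a sum of two repulsive potentials with convex level surfaces, in dimensions $d\ge3$ and for all intercritical powers. The trapped trajectories are unstable and must lie on one line. Lafontaine and Laurent [LL] treated the analogous obstacle problem for the critical wave equation.

Under stronger trapping, Lafontaine and Shakarov [LS1, LS2] obtained scattering for related equations by adding damping. For general potentials without damping, Tao [T2] (radial, $d\ge11$) and Soffer and Stewart [SS] ($d=1$) split solutions into radiation and a localized part, which is not shown to vanish. Whether repulsivity is needed for scattering is posed as an open question in [H] and [FV].

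### The result

Let $\mathcal V$ be any one of the following Baire spaces, with its natural topology:

- **(a)** the nonnegative Schwartz functions;
- **(b)** the nonnegative $V$ with $V,\nabla V\in L^{3/2}(\langle x\rangle^\beta dx)$, for a fixed $\beta>0$;
- **(c)** the real Schwartz functions $V$ such that $\int|\nabla f|^2+V|f|^2\ge c\int|\nabla f|^2$ for some $c>0$ and all $f\in H^1$.

**Theorem 1.** *For each $M>0$ there is an open dense set $\mathcal G_M\subset\mathcal V$ such that, for $V\in\mathcal G_M$, every solution of (1) with $\sup_t\|u(t)\|_{H^1}\le M$ scatters. Consequently, for $V$ in a dense $G_\delta$ subset of $\mathcal V$, every $H^1$ solution of (1) scatters.*

Class (b) with $\beta>4/3$ is the decay class of [L]. Thus, for the three-dimensional cubic equation, all three geometric hypotheses of [L] can be removed generically. The theorem applies arbitrarily close to any sum of bumps in any position. It also applies to wells behind arbitrarily high barriers, where an open set of classical trajectories is trapped.

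We do not prove scattering for every $V\in\mathcal V$, and we do not treat the other powers and dimensions of [L]. The proof uses that the nonlinearity is a polynomial.

### Method

Scattering can fail only if there is a nonzero solution that radiates in neither time direction (§2). Such a solution continues analytically under complex dilations (§§3–5). At the angles $\pm\pi/4$ the equation becomes a heat equation, and the maximum principle gives nearly sharp decay of its angular Fourier modes (§6).

We then add a tiny, distant potential of very high angular frequency. It converts the positive time frequencies of the solution into radiation that the nonlinear term cannot cancel (§7). Generically, therefore, non-radiating solutions have no positive frequencies on average, which contradicts positivity of the energy (§8).

Several tools are borrowed. Non-radiating solutions and their incoming/outgoing analysis come from Tao [T1, T2]; see also [LiS]. The smoothing argument is in the spirit of Hale–Raugel [HR]. Complex dilation goes back to Aguilar–Combes [AC], and §5 uses the classical Morrey–Nirenberg induction. The destruction of localized solutions by coupling to the continuous spectrum appears, perturbatively, in [Si, SW]. The test in §7 was suggested by corner scattering [BPS].

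**Notation.** We write $P=i\partial_t+\Delta$, $F=Vu+|u|^2u$ and $r=|x|$. The angle between $x$ and the $x_3$-axis is $\vartheta$. The Schwartz space is $\mathcal S$.

## 2. Non-radiating solutions

All our potentials lie in $W^{1,3/2}\subset L^{3/2}\cap L^3$. Besides [GV], we use two known facts.

First, for real $V\in L^{3/2}\cap L^3$, equation (1) is globally well posed in $H^1$, with uniqueness in $L^\infty_tH^1$ [C]. Solutions are bounded in $H^1$ and conserve the mass and the energy
$$\mathcal E=\int\tfrac12|\nabla u|^2+\tfrac12V|u|^2+\tfrac14|u|^4 .$$

Second, for $V\in\mathcal V$ one has $\|e^{it(\Delta-V)}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$. For (a) and (b) see [BG] and [H, Lemma 2.1]. For (c) see [GS]; coercivity excludes negative eigenvalues and a zero eigenvalue or resonance. By [KT], for $t_0\in I$,
$$
\|v\|_{L^2(I;L^6)}\lesssim\|v(t_0)\|_2+\|(P-V)v\|_{L^2(I;L^{6/5})}.\tag{2}
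$$

Let $\mathcal N(V,M)$ be the set of solutions with $\sup_t\|u(t)\|_{H^1}\le M$ and $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. This set is invariant under time translation. A scattering element has zero mass, so $\mathcal N(0,M)=\{0\}$.

For every solution, $F$ is bounded in $L^1\cap L^2$. Hence, for $\phi\in\mathcal S$,
$$
\Big|\frac d{dt}\langle u(t),e^{it\Delta}\phi\rangle\Big|\lesssim|t|^{-3/2}\|\phi\|_1 .\tag{3}
$$
So the weak limits of $e^{-it\Delta}u(t)$ always exist. Both vanish if and only if
$$
|\langle u(t),e^{it\Delta}\phi\rangle|\lesssim|t|^{-1/2}\|\phi\|_1,\tag{4}
$$
where the constant depends only on $M$ and $\|V\|_2$. In that case, in $\mathcal S'$,
$$
u(t)=-i\int_0^\infty e^{i\tau\Delta}F(t-\tau)\,d\tau=i\int_0^\infty e^{-i\tau\Delta}F(t+\tau)\,d\tau.\tag{5}
$$

**Lemma 2.** *Let $V_n$ be bounded in $L^{3/2}\cap L^3$ and converge to $V$ in $L^{3/2}_{\rm loc}$. Let $u_n$ be corresponding solutions, bounded by $M$ in $H^1$. Then a subsequence converges in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ to a solution with potential $V$. If $u_n\in\mathcal N(V_n,M)$, the limit lies in $\mathcal N(V,M)$.*

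*Proof.* The functions $\partial_tu_n$ are bounded in $H^{-1}$. Rellich's theorem and Arzelà–Ascoli give convergence in $C_{\rm loc}(\mathbb R;L^p_{\rm loc})$ for $p<6$. The equation and (4) pass to the limit. ∎

Summing the Gagliardo–Nirenberg inequality over unit cubes gives
$$
\|f\|_{10/3}^{10/3}\lesssim\sup_y\|f\|_{L^2(B(y,1))}^{4/3}\|f\|_{H^1}^2.\tag{6}
$$
Apply Lemma 2 to translates $u_n(t_n+\cdot,x_n+\cdot)$ with $|x_n|\to\infty$, and use $\mathcal N(0,M)=\{0\}$ and (6). This gives
$$
\lim_{\rho\to\infty}\sup_t\|u(t)\|_{L^p(r>\rho)}=0\qquad(2<p<6),\tag{7}
$$
uniformly for $u\in\mathcal N(V,M)$ and $V$ in a bounded subset of $\mathcal S$.

**Lemma 3.** *The set $\mathcal G_M=\{V\in\mathcal V:\mathcal N(V,M)=\{0\}\}$ is open. If $V\in\mathcal G_M$, every solution bounded by $M$ in $H^1$ scatters.*

*Proof.* Let $u$ be such a solution, and let $u_+$ be the weak limit of $e^{-it\Delta}u(t)$ at $+\infty$. Take $t_n\to+\infty$ and arbitrary $x_n$, and set $u_n=u(t_n+\cdot,x_n+\cdot)$. Integrating (3) from $t$ to $+\infty$, or from $-t_n$ to $t$, gives
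$$
\langle u_n(t),e^{it\Delta}\phi\rangle=\langle e^{it_n\Delta}f,\phi(\cdot-x_n)\rangle+O(|t|^{-1/2}\|\phi\|_1).
$$
Here $f=u_+$ if $t>0$, and $f=u(0)$ if $-t_n<t<0$. The first term on the right tends to zero by dispersion. So every subsequential limit of $u_n$ is non-radiating, for a translate of $V$ or for the zero potential, and therefore vanishes. By (6), $\|u(t)\|_3\to0$.

We have $\||u|^2g\|_{6/5}\le\|u\|_3^2\|g\|_6$ and $\nabla V\in L^{3/2}$. Applying (2) first to $u$ and then to $\nabla u$ gives $u\in L^2([T,\infty);W^{1,6})$ for large $T$. Thus $F\in L^2([T,\infty);W^{1,6/5})$, and the free Strichartz estimate gives scattering. Negative times are treated in the same way.

Now let $V_n\to V\in\mathcal G_M$ and $u_n\in\mathcal N(V_n,M)$. Lemma 2 and (6) give $\|u_n\|_{L^\infty L^3}\to0$. In (2) we can then absorb both $(V_n-V)u_n$ and the cubic term. So $u_n\in L^2(\mathbb R;L^6)$ for large $n$. It follows that $e^{-it\Delta}u_n(t)$ converges strongly in $L^2$, and hence $u_n=0$. ∎

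It remains to prove that $\mathcal G_M$ is dense. **In §§3–7, $V$ ranges over a bounded set of real Schwartz functions and $u\in\mathcal N(V,M)$. All constants are uniform in $V$ and $u$.**

## 3. Smoothness and decay

**Lemma 4.** *For all $j$, $\gamma$ and $\varepsilon>0$,*
$$|\partial_t^j\partial_x^\gamma u|\lesssim\langle x\rangle^{-3/2-2j-|\gamma|+\varepsilon}.$$

*Proof.* **Step 1: a linear estimate.** Put
$$Y=L^5+L^7,\qquad Y'=L^{5/4}\cap L^{7/6},\qquad Z=L^{7/5}\cap L^{5/3}.$$
Then $Z\cdot Y\subset Y'$, and $\|e^{i\tau\Delta}\|_{Y'\to Y}\lesssim\min(\tau^{-9/10},\tau^{-15/14})$ is integrable on $(0,\infty)$.

Suppose that $v\in L^\infty_tY$ satisfies
$$
v(t)=-i\int_0^\infty e^{i\tau\Delta}(q_1v+q_2\bar v+f)(t-\tau)\,d\tau,
$$
where $q_1,q_2$ are bounded in $L^\infty_tZ$ with uniformly vanishing spatial tails. Let $K_\delta$ be a compactly supported spatial mollifier at scale $\delta$. We claim that, for some fixed $\delta>0$,
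$$
\|v\|_{L^\infty Y}\lesssim\|K_\delta v\|_{L^\infty_{t,x}}+\|f\|_{L^\infty Y'}.\tag{8}
$$

Absorbing the tails of $q_1,q_2$ gives $\|v\|\lesssim\|1_Bv\|+\|f\|$ for a large ball $B$. Given $\varepsilon>0$, let $v_1$ be the part of the integral coming from $1_{r\le\rho}(q_1v+q_2\bar v)$ and $\tau\in[1/\rho,\rho]$. For large $\rho$ we have $\|v-v_1\|\le\varepsilon\|v\|+C\|f\|$. The explicit kernel of $e^{i\tau\Delta}$ gives $|\nabla v_1|\le C_\rho\|v\|$ near $B$. Therefore
$$\|1_B(1-K_\delta)v\|\le(2\varepsilon+C_\rho\delta)\|v\|+C\|f\|.$$
Choosing $\varepsilon$ and then $\delta$ small proves (8).

**Step 2: smoothness.** We have $u\in L^\infty Y$. Assume that all derivatives of order at most $k$ lie in $L^\infty Y$, and apply (8) to a difference quotient $v$ of a derivative of order $k$. The coefficients $q_i$ are built from $V$ and products of two translates of $u$ or $\bar u$, so (7) controls their tails. The term $K_\delta v$ is controlled by the mass.

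The source $f$ consists of lower-order terms with a Schwartz factor and, for $k\ge1$, cubic terms of total order $k+1$ in which each factor has order at most $k$. The cubic terms are bounded in $Y'$:

- If $k=1$, use $u\in L^\infty$ and $\nabla u\in L^2\cap Y\subset L^2\cap L^5$.
- If $k\ge2$, interpolate on unit cubes $Q$ between $\|u\|_{L^5(Q)}\in\ell^2$ and $\|u\|_{W^{k,5}(Q)}\in\ell^7$. The product lies in $\ell^p(L^{5/3}(Q))$ with $\frac1p=\frac32-\frac5{14}\cdot\frac{k+1}k>\frac67$, and this space embeds in $Y'$.

By induction, all spatial derivatives of $u$ are bounded.

**Step 3: decay.** Let $d_k(\rho)=\sup_{t,\,r\ge\rho}|\nabla^ku|$. By (7) and Step 2, $d_0(\rho)\to0$. Fix $x_0$ with $|x_0|=\rho$ large. By Bernstein's inequality, frequencies below $\rho^{-1+\varepsilon}$ contribute $O(\rho^{-(1-\varepsilon)(k+3/2)})$ to $\nabla^ku(t,x_0)$.

Split each higher dyadic piece $|\xi|\sim\lambda$ smoothly into two parts, supported in $\pm\xi\cdot x_0\ge-\rho|\xi|/2$. Use the second formula in (5) for the sign $+$, and the first for the sign $-$. The resulting kernels $\mathcal K_\lambda^\pm(\tau,y)$ have phase $(x_0-y)\cdot\xi\pm\tau|\xi|^2$.

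For $|y|\le\rho/4$, the $\xi$-gradient of the phase is $\gtrsim\rho+\tau\lambda$. So $|\mathcal K^\pm_\lambda|\lesssim_n\lambda^3(\lambda\rho+\lambda^2\tau)^{-n}$ there, and this region contributes $O(\rho^{-n})$ in total, for every $n$.

For $|y|\ge\rho/4$, use $\|\mathcal K^\pm_\lambda\|_{L^1_\tau L^7_y}\lesssim\lambda^{4/7}$, which follows from dispersion and scaling. Put $\sigma=\|\nabla^kF\|_{L^\infty_tL^{7/6}(r\ge\rho/4)}$. Use the kernel bound for $\lambda\le\sigma^{-\varepsilon}$ and Step 2 for larger $\lambda$. After renaming $\varepsilon$, and provided $\sigma\lesssim1$, we get
$$
d_k(\rho)\lesssim\rho^{-k-3/2+\varepsilon}+\sigma^{1-\varepsilon}.
$$

For $k=0$, the mass bound gives $\||u|^3\|_{L^{7/6}(r\ge\rho/4)}\lesssim d_0(\rho/4)^{9/7}$. Hence $d_0(\rho)\lesssim\rho^{-3/2+\varepsilon}+d_0(\rho/4)^{5/4}$. Since $d_0\to0$, iteration gives $d_0(\rho)\lesssim\rho^{-3/2+\varepsilon}$.

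For $k\ge1$, the bounds for lower derivatives give
$$\sigma\lesssim\rho^{-3/7+\varepsilon}\big(d_k(\rho/4)+\rho^{-k-3/2}\big).$$
Starting from $d_k\lesssim1$, finitely many iterations give the claim. Time derivatives are then estimated from the equation. ∎

## 4. Two weighted inequalities

Let $\|\cdot\|_*$ denote the norm of $L^2(dt\,dx/r^3)$.

**Lemma 5.** *Let $v\in C_c^\infty(\mathbb R\times(\mathbb R^3\setminus0))$. The following hold with absolute constants.*

*(i) For $b\ge1$, in $L^2(dt\,dx)$,*
$$\|r^{b+1}\nabla v\|\lesssim b\|r^bv\|+b^{-1/2}\|r^{b+2}Pv\|.$$

*(ii) Let $\varpi=(r/R_0)(1+r/\Lambda)^{-2/3}$ with $R_0,\Lambda>0$. If $n$ is sufficiently large and $v$ contains only spherical harmonics of degree at least $n$, then*
$$\|\varpi^nv\|_*\lesssim n^{-1}\|r^2\varpi^nPv\|_* .$$

*Proof.* Write $r=e^s$, and use primes for $\partial_s$. For a real function $\Phi(s)$, put $a=\Phi'$, $w=r^{1/2}e^\Phi v$ and $G=r^{5/2}e^\Phi Pv$. Then
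$$
G=w''+\mathcal Tw-Aw,\qquad \mathcal T=ie^{2s}\partial_t+\Delta_{S^2}+a^2-\tfrac14,\qquad A=2a\partial_s+a'.
$$
In $L^2(dt\,ds\,d\omega)$ we have $\operatorname{Re}\langle \mathcal Tw,Aw\rangle=-\langle a\mathcal T'w,w\rangle$. When $G$ is paired with $Aw+2aw$, the time derivatives therefore cancel. Integration by parts gives
$$
\begin{aligned}
-\operatorname{Re}\langle G,Aw+2aw\rangle={}&\|Aw\|^2+\int2(a+a')|w'|^2+2a|\nabla_\omega w|^2\\
&+\int\big(2a(\tfrac14-a^2)+2a^2a'-2aa'-a''-\tfrac12a'''\big)|w|^2 .
\end{aligned}
$$

For (i), take $a=b+1$. Cauchy–Schwarz gives
$$\|w'\|^2+\|\nabla_\omega w\|^2\lesssim a^2\|w\|^2+a^{-1}\|G\|^2,$$
which implies the claim.

For (ii), take $w=\varpi^nv$. With $p=r/(r+\Lambda)$ and $q=\frac23np$, we have
$$
a=n-\tfrac12-q,\qquad a'=-q(1-p),\qquad a\ge a+a'\ge\tfrac n3-\tfrac12,\qquad|a''|+|a'''|\lesssim q.
$$
On each sphere, $\int|\nabla_\omega w|^2\ge n(n+1)\int|w|^2$. Moreover,
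$$2a\big((n+\tfrac12)^2-a^2\big)\ge4a^2(1+q),\qquad 2a^2a'\ge-2a^2q .$$
So for large $n$ the right side of the identity is at least $\|Aw\|^2+4\|aw\|^2$. Hence $\|aw\|\lesssim\|G\|$. ∎

By cutting off in $s$ and then in $t$, both inequalities extend to smooth $v$ for which $w$, $\nabla_{s,\omega}w$ and $G$ are square integrable.

## 5. Analytic continuation

Let
$$\Omega=\{z\in\mathbb C^3:|z-e^{i\theta}x|<|x|/100\text{ for some }x\in\mathbb R^3,\ |\theta|\le\pi/3\}.$$
We now assume:

**(H1)** $V$ extends holomorphically to $\Omega$, with $|V(z)|\le C_0(1+|z|)^{-3}$.

Constants may depend on $C_0$. We write $f^\theta(x)=f(e^{i\theta}x)$.

**Lemma 6.** *There are $\theta_0,r_1,C>0$ such that $u(t,\cdot)$ continues holomorphically to a neighbourhood of $\{\zeta\omega:\zeta\in\Sigma,\ \omega\in S^2\}$, where*
$$\Sigma=\{\zeta\ne0:|\arg\zeta|\le\theta_0\}\cup\{|\zeta|\ge r_1,\ |\arg\zeta|\le\pi/3\},$$
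*and $|u(t,\zeta\omega)|\le C/|\zeta|$. For $r\ge r_1$ and $|\theta|\le\pi/3$,*
$$
|\partial^\gamma u^\theta|\le C^{|\gamma|+1}|\gamma|!\,r^{-4/3-|\gamma|},\tag{9}
$$
$$
(i\partial_t+e^{-2i\theta}\Delta)u^\theta=V^\theta u^\theta+(u^\theta)^2\,\overline{u^{-\theta}}.\tag{10}
$$

*Proof.* **Step 1: small angles.** Let $\mu=\langle x\rangle^{1/3}r^{-3/2}(1+t^2/r^4)^{-1/2}$. Then $r|\nabla\mu|+r^2|P\mu|\lesssim\mu$. Apply Lemma 5(i) to $\mu v$. For $b\ge b_0$, the factor $b^{-1/2}$ lets us absorb the gradient term in the commutator. Thus, whenever the three norms are finite,
$$
\|\mu r^{b+1}\nabla v\|\lesssim b\|\mu r^bv\|+\|\mu r^{b+2}Pv\|.\tag{11}
$$

Define
$$
\|w\|_{Y_i}=\sup_{t_0}\sum_{j\le1,\,|\gamma|\le i}\|\mu(t-t_0,x)\,r^{2j+|\gamma|}\partial_t^j\partial_x^\gamma w\|_{L^2},
\qquad\|v\|_{(k)}=\sum_{i=0}^2(k+1)^{2-i}\|r^kv\|_{Y_i}.
$$
By the Leibniz rule, moving $r^k$ outside the derivatives gives an equivalent norm, uniformly in $k$. So (11) yields
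$$
\|\nabla v\|_{(k+1)}\lesssim(k+1)\|v\|_{(k)}+\|Pv\|_{(k+2)}\qquad(k\ge b_0).\tag{12}
$$

On each box $\{|t-t_1|\le\rho^2,\ \rho\le r\le2\rho\}$, the weight $\mu(t-t_0,x)$ is comparable to a constant. After rescaling the box to unit size, the $H^1_tH^2_x$ norm of $w$ is $\lesssim\rho^{-1}\langle\rho\rangle^{-1/3}\|w\|_{Y_2}$. This space embeds in $L^\infty$ and acts by multiplication on $H^1_tH^i_x$ for $i\le2$. Consequently
$$
|w|\lesssim r^{-1}\langle x\rangle^{-1/3}\|w\|_{Y_2},\qquad
\|r^2w_1w_2w_3\|_{Y_i}\lesssim\|w_1\|_{Y_i}\|w_2\|_{Y_2}\|w_3\|_{Y_2}.
$$
Putting the factor with the largest $k_l$ first, we obtain
$$\|v_1v_2v_3\|_{(k_1+k_2+k_3+2)}\lesssim\prod_l\|v_l\|_{(k_l)}.$$
By (H1) and Cauchy's estimates, we also have
$$\|(\partial^\gamma V)v\|_{(k+|\gamma|+2)}\le C^{|\gamma|+1}|\gamma|!\,\|v\|_{(k)}.$$

Set $\alpha_k=\max_{|\gamma|=k}\|\partial^\gamma u\|_{(k)}/k!$. By Lemma 4, each $\alpha_k$ is finite, with a bound uniform in $u$ and $V$. For $k\ge b_0$, (12) and the Leibniz rule give
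$$
\alpha_{k+1}\le C\Big(\sum_{j\le k}C^j\alpha_{k-j}+\sum_{k_1+k_2+k_3=k}\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}\Big).\tag{13}
$$
For small $\tau$, the sums $S_n=\sum_{k\le n}\alpha_k\tau^k$ therefore satisfy $S_{n+1}\le C_1+C\tau(S_n+S_n^3)$. Decreasing $\tau$, we get $S_n\le2C_1$ for all $n$. Thus
$$|\partial^\gamma u|\le C^{|\gamma|+1}|\gamma|!\,r^{-1-|\gamma|}\langle x\rangle^{-1/3}.$$
This gives the continuation and the bounds for $|\theta|\le\theta_0$. Equation (10), integrated in time, follows from the identity theorem.

**Step 2: larger angles.** Suppose that (9) and (10) have been obtained, for large $r$, up to angles $\pm\theta$ with $\theta_0\le\theta\le\pi/3$. For $|x_0|=\rho$ large and $|y|<1/2$, put
$$f_\pm(t,y)=\rho\,u^{\pm\theta}(\rho^2t,x_0+\rho y).$$
Then $|f_\pm|\le C\rho^{-1/3}\le1$, and $f_\pm$ solve (10) with uniformly analytic potentials.

The operators $\mathcal L=i\partial_t+e^{\mp2i\theta}\Delta$ are forward or backward parabolic, uniformly in $\theta\in[\theta_0,\pi/3]$. Their Gaussian fundamental solutions give the standard interior estimate
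$$
\sup_t|\nabla f(t,y)|\lesssim d^{-1}\sup_{\mathbb R\times B(y,d)}|f|+d\sup_{\mathbb R\times B(y,d)}|\mathcal Lf|.
$$
Apply it to $\partial^\gamma f_\pm$ with $|\gamma|=k$ and $d=(\frac12-|y|)/(k+2)$. It shows that the numbers
$$\tilde\alpha_k=\max_{\pm,\,|\gamma|=k}\ \sup\,(\tfrac12-|y|)^k|\partial^\gamma f_\pm|/k!$$
satisfy (13) for all $k\ge0$. Since $\tilde\alpha_0\le1$, we get $\sum\tilde\alpha_k\tau^k\le2\tilde\alpha_0$, where $\tau$ depends only on $\theta_0$ and $C_0$.

So $u$ continues to complex balls of radius $c|x_0|$ about $e^{\pm i\theta}x_0$, with bound $C|x_0|^{-4/3}$. Here $c$ is the same at every step. The local continuations agree, because they agree on the totally real planes $e^{\pm i\theta}\mathbb R^3$. We have gained a fixed angle, at the cost of increasing $r_1$ and $C$. Finitely many steps reach $\pi/3$. ∎

## 6. Decay of the angular modes

Let $\mathcal R_\varphi$ be the rotation by $\varphi$ about the $x_3$-axis, and put
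$$f_m(x)=\frac1{2\pi}\int_0^{2\pi}e^{-im\varphi}f(\mathcal R_\varphi x)\,d\varphi,\qquad c_m=\frac1{1+m^2}.$$
The function $f_m$ contains only spherical harmonics of degree at least $|m|$.

For a large parameter $R$, set
$$
L=R^{8/5},\qquad N=\lfloor e^L\rfloor,\qquad n(m)=\min(|m|,N),\qquad
\Theta_0=\frac{\sin\vartheta}{r^{1/10}(1+r/R)^{9/10}} .
$$
In addition to (H1), we assume:

**(H2)** $|V^{\pm\pi/4}_m|\le C_0c_mr^{-4}\Theta_0^{n(m)}$ for $r\ge1$ and all $m$.

**Lemma 7.** *There are $r_0$ and $C$, independent of $R$, such that for large $R$, all $m$ and $r\ge r_0$,*
$$
|u_m|\le Cc_m\,r^{-1}\big(CR^{9/10}r^{1/L-1}\big)^{n(m)}.\tag{14}
$$

*Proof.* **Step 1: a first bound.** There is $K\ge1$ such that, for $r\ge2r_1$ and $|\theta|\le\pi/4$,
$$
|u^\theta_m|\le Cc_mr^{-4/3}\min(1,K\sin\vartheta)^{|m|}.\tag{15}
$$
Away from the axis, integrate by parts twice in $\varphi$. Near the axis, expand in $(x_1,x_2)$ using (9). Monomials of degree less than $|m|$ have no $m$-th mode, and enlarging $K$ supplies the factor $c_m$. In particular, (14) holds for $m=0$.

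**Step 2: barriers.** We will choose $\varepsilon_0$ small, then $r_0$ large, then $R$ large. For $r\ge r_0$ define
$$
k=(r/r_0)^{9/10+1/L}(1+r/R)^{-9/10},\qquad
\kappa=\frac{r\partial_rk}k=\frac9{10}\,\frac R{R+r}+\frac1L,
$$
$$
\eta=\varepsilon_0k^{-9/10},\qquad\Theta=2K\,\frac{r_0k}{r}\sin\vartheta .
$$
Then $k\ge\frac12$, and $\kappa\in(0,1)$ is decreasing. Also
$$\varepsilon_0r_0/r\le\eta\le2\varepsilon_0,\qquad\Theta_0\le\Theta\le2K(r/r_0)^{-1/20}.$$
Put $B_0=Cr^{-4/3}$, with $C$ from (15), and
$$B_m=c_m\,r^{-1}\eta\,\min(1,\Theta)^{n(m)}\qquad(m\ne0).$$
The set $\{\Theta\ge1\}$ lies in $r\le(2K)^{20}r_0$. So for large $r_0$, (15) gives $|u_m^\theta|\le B_m$ on this set and on $r=r_0$.

Let $m\ne0$ and $n=n(m)$. We work in $\mathcal D=\{r>r_0,\ 0<\Theta<1\}$. With $D=r\partial_r$ and $h_n=r^{-n-1}\sin^n\vartheta$, every radial function $\phi$ satisfies
$$
\Big(-\Delta+\frac{n^2}{r^2\sin^2\vartheta}\Big)(h_n\phi)=r^{-2}h_n\big((2n+1)D\phi-D^2\phi\big).
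$$
In $\mathcal D$, $B_m$ is a constant multiple of $h_nk^p$ with $p=n-\frac9{10}$. We have $Dk^p=p\kappa k^p$ and $D^2k^p\le p^2\kappa k^p$. Since $p(2n+1-p)\ge\frac15$ and $|m|\ge n$,
$$
\Big(-\Delta+\frac{m^2}{r^2\sin^2\vartheta}\Big)B_m\ge\frac{\kappa}{5r^2}B_m\quad\text{in }\mathcal D.\tag{16}
$$

Write $*$ for convolution in the index. The function $n(\cdot)$ is subadditive, and $c*c\lesssim c$. If three indices sum to $m\ne0$, at least one of them is nonzero. Using also (H2) and $\eta\ge1/r$, we get
$$
(B*B*B)_m+\sum_j|V_j^{\pm\pi/4}|B_{m-j}\le Cr^{-2}(\eta^2+r^{-2/3})B_m\le\frac\kappa{5r^2}B_m.\tag{17}
$$
To check the last inequality, consider two ranges.

- For $r\le R$ we have $\kappa\ge9/20$, so it follows from the choice of $\varepsilon_0$ and $r_0$.
- For $r\ge R$ we have $\eta^2\lesssim_{r_0}R^{-81/50}=o(1/L)$, and $\kappa\gtrsim(R/r)^{2/3}L^{-1/3}=R^{2/15}r^{-2/3}$. So it holds for large $R$.

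**Step 3: comparison.** Let $b_m(x)$ be the supremum of $|u^{\pm\pi/4}_{\pm m}(t,x)|$ over $t$ and all signs. Let
$$d=\sup_{m,\ r\ge r_0}r^{1/2}(b_m-B_m)_+,$$
which is finite by (15). We have $\sum_m(b_m+B_m)\le C(\varepsilon_0+r^{-1/3})/r$. Telescoping the products and using (17), we bound the $m$-th mode of the right side of (10), for $m\ne0$ and $\theta=\pm\pi/4$, by
$$\frac\kappa{5r^2}B_m+\frac d8r^{-5/2}.$$

At these angles (10) is a forward or backward heat equation. Kato's inequality gives
$$
\Big(\pm\partial_t-\Delta+\frac{m^2}{r^2\sin^2\vartheta}\Big)|u_m^{\pm\pi/4}|\le\frac\kappa{5r^2}B_m+\frac d8r^{-5/2}.
$$
By (16) and $-\Delta r^{-1/2}=\frac14r^{-5/2}$, the function
$$g=|u_m^{\pm\pi/4}|-B_m-\tfrac d2r^{-1/2}$$
is a bounded subsolution on $\mathbb R\times\mathcal D$. It is nonpositive on $\partial\mathcal D$; on the axis, use $u_m^\theta=0$. Its positive part tends to zero at spatial infinity, uniformly in $t$.

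Hence, for $\varepsilon>0$, $(g-\varepsilon)_+$ is a bounded subsolution of the forward or backward heat equation for all time, supported in a fixed bounded set. It must vanish. This gives $d\le d/2$, so $d=0$.

**Step 4: return to real $x$.** Fix $t$, $\omega\in S^2$ and $m\ne0$. The function $k(\zeta)$ is holomorphic and nonvanishing on $\{|\zeta|\ge r_0,\ |\arg\zeta|\le\pi/4\}$, and $|k(\zeta)|\ge k(|\zeta|)$. On the boundary of this region, Steps 2 and 3 give
$$|u_m(t,\zeta\omega)|\le c_m\varepsilon_0(2Kr_0)^n\,\big|\zeta^{-n-1}k(\zeta)^{n-9/10}\big| .$$
The quotient of the two holomorphic functions grows at most polynomially. By Phragmén–Lindelöf, the inequality holds for real $\zeta\ge r_0$. Since $\frac12\le k(r)\le R^{9/10}r^{1/L}$, this proves (14). ∎

## 7. A perturbation that forces radiation

Fix $\chi\in C_c^\infty(\mathbb R)$ with $\|\chi\|_2=1$, and let $\chi_T(t)=T^{-1/2}\chi(t/T)$. Let $\mathcal A_{y,\varrho}u(t)$ be the average of $u(t)$ over the horizontal circle with centre $y$ and radius $\varrho$. We use $\hat v(\lambda)=\int e^{i\lambda t}v\,dt$, so that $P$ becomes $\lambda+\Delta$.

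**Proposition 8.** *There are real $W_R\in\mathcal S$, with $W_R\to0$ in $\mathcal S$ and $\|e^{\langle x\rangle}W_R\|_\infty\to0$ as $R\to\infty$, that have the following property. Let $V_0=Q(x)e^{-\langle x\rangle}$ with $Q$ a real polynomial. Let $M,\varrho,\delta>0$ and $h\in C_c^\infty((0,\infty))$. Then for every sufficiently large $R$ there is $T$ such that*
$$\|\chi_T\,h(i\partial_t)\mathcal A_{0,\varrho}u\|_{L^2(\mathbb R)}<\delta\qquad\text{for all }u\in\mathcal N(V_0+W_R,M).$$

*Proof.* Constants are independent of $R$ and $T$ unless marked otherwise. As in §6, $u_0$ denotes the zeroth angular mode.

**Step 1: the perturbation.** Keep $L$ and $N$ from §6. Put $R_0=R^{11/12}$ and $J=\lceil N^{1/8}\rceil$. For $1\le j\le J$ let
$$
\rho_j=R(1+j/J),\qquad\ell_j=2N-j\lceil\sqrt N\,\rceil\in[\tfrac32N,2N].
$$
Define
$$
E_j=\Big(\frac{4\rho_j^2R_0(x_1+ix_2)}{(\rho_j^2+r^2)^2}\Big)^{\ell_j},\qquad
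W_R=N^2e^{-\langle x\rangle}\sum_{j=1}^J(E_j+\overline{E_j}).
$$
The function $E_j$ has angular mode $\ell_j$, and
$$
w_j:=(r/R_0)^{\ell_j}|E_j|=\frac{\sin^{\ell_j}\vartheta}{\cosh^{2\ell_j}(\log(r/\rho_j))},\qquad\|w_j\|_{L^2(dx/r^3)}\lesssim N^{-1/2}.\tag{18}
$$

On $\Omega$, and on the strip $|\operatorname{Im}z|\le1$, we have $|\rho_j^2+z\cdot z|\gtrsim R^2+|z|^2$. There the holomorphic extensions of $E_j$ and $\overline{E_j}$ are bounded by
$$\Big(CR^{-1/12}\,\frac{|(z_1,z_2)|}{|z|}\,(1+|z|/R)^{-3}\Big)^{3N/2}.$$
Since $\frac1{12}\cdot\frac32>\frac1{10}$, for large $R$ this is at most $2^{-N}$, and at most $2^{-N}\Theta_0^N$ at $z=e^{\pm i\pi/4}x$. The two convergence statements follow, by Cauchy's estimates on the strip.

On $\Omega$ we have $\operatorname{Re}(1+z\cdot z)^{1/2}\gtrsim1+|z|$. Moreover, $V_0$ has finitely many modes, the $m$-th of which contains the factor $\sin^{|m|}\vartheta$, and $\Theta_0\ge\sin\vartheta/(2r)$ for $r\ge1$. Hence $V=V_0+W_R$ stays in a bounded subset of $\mathcal S$ and satisfies (H1) and (H2) with $C_0$ independent of $R$.

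Let $u\in\mathcal N(V,M)$ and
$$\varpi=(r/R_0)(1+r/N^3)^{-2/3}.$$
We have $r^{1/L}(1+r/N^3)^{-2/3}\le e^3$ and $R^{9/10}=o(R_0)$. So (14) gives
$$
\varpi^{n(m)}|u_m|\lesssim c_m2^{-n(m)}r^{-1}\qquad\text{on }\{\varpi\ge1\}.\tag{19}
$$
For $|m|\ge N$, (14) also gives $|u_m|\le C_R\langle x\rangle^{-0.95N}$. By interpolation with Lemma 4, the derivatives of $u_m$ of order at most two are $O_R(\langle x\rangle^{-0.9N})$. Since $\varpi^{2N}=O_R(\langle x\rangle^{2N/3})$, all the norms and integrations by parts below are legitimate.

**Step 2: the response to the perturbation.** Let $v=\chi_Tu$, $\bar n(m)=\min(|m|,2N)$, and
$$X=\sup_m\|1_{\varpi\ge1}\varpi^{\bar n(m)}v_m\|_*<\infty .$$
We claim that, for $T$ large depending on $R$,
$$
X\lesssim JN^{1/2}.\tag{20}
$$
Modes with $|m|\le N$ contribute $O(1)$, by (19). For $|m|>N$ we estimate
$$Pv_m=\chi_TF_m+i\chi_T'u_m$$
in the norm $\|r^2\varpi^{\bar n(m)}\,\cdot\,\|_*$.

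*The cutoff and the inner region.* The term $\chi_T'u_m$ contributes $O_R(1/T)$, which is at most $1$ for large $T$. The region $\varpi\le1$ contributes $O(1)$, because $|F|\lesssim\langle x\rangle^{-4}$. The remaining estimates are on $\varpi\ge1$.

*The cubic term.* If $m=m_1+m_2+m_3$ and $|m_1|$ is the largest, then
$$\bar n(m)\le\bar n(m_1)+n(m_2)+n(m_3).$$
This is subadditivity if $|m_2|,|m_3|\le N$; otherwise the right side is at least $2N$. Apply (19) to the two factors with the smaller indices, and sum over $m_2$ and $m_3$. The contribution is $O(X)$.

*The term $V_0u$.* This contributes $O(X)$, since $V_0$ has finitely many modes and decays exponentially.

*The term $W_Ru$.* Since $\ell_j\ge N$, we have $\bar n(m)\le\ell_j+n(m\mp\ell_j)$. By (18) and (19), the term containing $E_ju_{m-\ell_j}$ or $\overline{E_j}u_{m+\ell_j}$ contributes
$$
O\big(N^{3/2}\,2^{-n(m\mp\ell_j)}\big).\tag{21}
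$$

Lemma 5(ii), with $n=\bar n(m)$, now gives $X\lesssim1+N^{-1}(X+JN^{3/2})$. This proves (20).

Now fix $j$ and take $m=\ell=\ell_j$. Every term in (21) except the one containing $E_ju_0$ gains a factor $2^{-\sqrt N}$. Therefore
$$
Pv_\ell=N^2e^{-\langle x\rangle}E_jv_0+f,\qquad\|r^2\varpi^\ell f\|_*\lesssim JN^{1/2}.\tag{22}
$$

**Step 3: testing against a free wave.** Let $\mathsf j_\ell$ be the spherical Bessel function. By Poisson's formula,
$$
\phi_\ell(\sigma):=(2\ell+1)!!\,\sigma^{-\ell}\,\mathsf j_\ell(\sigma)=\frac{\int_{-1}^1(1-\tau^2)^\ell e^{i\sigma\tau}d\tau}{\int_{-1}^1(1-\tau^2)^\ell d\tau}.
$$
Taylor's formula, two integrations by parts, and $|\mathsf j_\ell|\le1$ give, respectively,
$$
|\phi_\ell(\sigma)-1|\le\frac{\sigma^2}\ell,\qquad|\phi_\ell(\sigma)|\lesssim\min\Big(1,\frac\ell{\sigma^2}\Big),\qquad|\phi_\ell(\sigma)|\le\Big(\frac{2\ell+1}\sigma\Big)^\ell .
$$

For $\lambda\in\operatorname{supp}h$, the function
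$$\psi_\lambda=\Big(\frac{x_1-ix_2}{R_0}\Big)^\ell\phi_\ell(\sqrt\lambda\,r)$$
is a bounded solution of $(\Delta+\lambda)\psi_\lambda=0$. It satisfies
$$
|\psi_\lambda|\lesssim\varpi^\ell\sin^\ell\vartheta\,\min(1,N/r^2).\tag{23}
$$
For $r\le N^2$, this follows from the second bound on $\phi_\ell$, since $(1+r/N^3)^{2\ell/3}\lesssim1$. For $r\ge N^2$, the third bound gives $(1+r/N^3)^{2\ell/3}|\phi_\ell(\sqrt\lambda r)|\le r^{-\ell/4}$.

Integration by parts gives $\int\widehat{Pv_\ell}(\lambda,x)\,\psi_\lambda(x)\,dx=0$. Also
$$\|r\sin^\ell\vartheta\min(1,N/r^2)\|_{L^2(dx/r^3)}\lesssim N^{1/4}.$$
So (22), (23), Cauchy–Schwarz and Plancherel yield
$$
N^2\Big\|h(\lambda)\int\hat v_0(\lambda,x)\,\phi_\ell(\sqrt\lambda r)\,d\nu_j(x)\Big\|_{L^2_\lambda}\lesssim JN^{3/4},\qquad d\nu_j=e^{-\langle x\rangle}w_j\sin^\ell\vartheta\,dx .
$$

By (18), the positive measure $\nu_j$ has mass at least $e^{-3R}/N$. All but $O(N^{-10})$ of this mass lies within distance $N^{-1/3}$ of the circle $\{r=\rho_j,\ x_3=0\}$. There $\phi_\ell(\sqrt\lambda r)=1+O(R^2/N)$. The map $x\mapsto v_0(\cdot,x)\in L^2_t$ is axisymmetric, bounded and Lipschitz, uniformly in $R$ and $T$.

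Define
$$g(\zeta)=h(i\partial_t)\big[\chi_T\,u_0(\cdot,\zeta e_1)\big]\in L^2(\mathbb R).$$
Dividing by the mass of $\nu_j$, we obtain
$$\|g(\rho_j)\|\lesssim N^{-1/3}+e^{3R}JN^{-1/4}.$$
The points $\rho_j$ have spacing $R/J$, the function $g$ is uniformly Lipschitz on the positive axis, and $e^{3R}=N^{o(1)}$. Hence, for large $R$,
$$
\|g(\zeta)\|\le N^{-1/9}\qquad(R\le\zeta\le2R).\tag{24}
$$

**Step 4: propagating smallness inward.** By Lemma 6, $g$ is holomorphic in the interior of $\Sigma$, with $\|g(\zeta)\|\le C/|\zeta|$. In particular, $\log\|g\|$ is subharmonic.

The map $\zeta\mapsto(\zeta-r_1)^{3/2}$ sends the sector $\{|\arg(\zeta-r_1)|<\pi/3\}\subset\Sigma$ onto the right half-plane. The image of $[R,2R]$ contains a slit $[\xi,2\xi]$ with $\xi\sim R^{3/2}$. By scaling and Hopf's lemma, the harmonic measure of this slit at points of $[1,2^{3/2}]$ is at least $cR^{-3/2}$. The two-constants theorem and (24) give
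$$
\|g(\zeta)\|\le C\exp(-cR^{-3/2}\log N)\le C\exp(-c'R^{1/10})\qquad(r_1+1\le\zeta\le r_1+2).
$$

Apply the two-constants theorem once more, in the fixed domain $\operatorname{int}\Sigma\cap\{|\zeta|>\frac12\min(\varrho,r_1)\}$. It shows that $\|g(\varrho)\|<\delta/2$ for large $R$, uniformly in $u$ and in all sufficiently large $T$.

Finally, $u_0(t,\varrho e_1)=\mathcal A_{0,\varrho}u(t)$, and the commutator $[h(i\partial_t),\chi_T]$ maps $L^\infty$ to $L^2$ with norm $O(1/T)$. Taking $T$ large completes the proof. ∎

## 8. Proof of Theorem 1

By Lemma 3, it suffices to show that $\mathcal G_M$ is dense. Class (a) embeds continuously and densely in class (b), so we may assume that $\mathcal V$ is (a) or (c).

**A dense family of potentials.** For $c>0$, the functions $Qe^{-c\langle x\rangle}$, with $Q$ a polynomial, are dense in $\mathcal S$. Indeed, suppose that $S\in\mathcal S'$ annihilates them. Then the Fourier transform of $e^{-c\langle x\rangle}S$ is holomorphic in a strip and vanishes to infinite order at the origin, so $S=0$.

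Every nonnegative Schwartz function is a limit in $\mathcal S$ of squares of real test functions. It is therefore a limit of functions $(Q^2+\varepsilon)e^{-\langle x\rangle}$ with $\varepsilon>0$. So in both classes there is a dense set of potentials $V_0$ of the form required in Proposition 8, for which $V_0+W_R\in\mathcal V$ when $R$ is large.

**The Baire argument.** Let $\mathcal O(y,\varrho,h,\delta)$ be the set of $V\in\mathcal V$ for which there is $T$ with
$$\|\chi_T\,h(i\partial_t)\mathcal A_{y,\varrho}u\|_{L^2}<\delta\qquad\text{for all }u\in\mathcal N(V,M).$$
By Lemma 4, the convergence of non-radiating solutions in Lemma 2 is bounded and locally uniform. So this set is open. It is dense by Proposition 8 and translation.

Choose a countable family of $h\in C_c^\infty((0,\infty))$ with no common zero in $(0,\infty)$. Intersect the sets $\mathcal O$ over this family and over rational $y$, $\varrho>0$ and $\delta>0$. The intersection is dense in $\mathcal V$. We show that every $V$ in it belongs to $\mathcal G_M$.

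**Rigidity.** Let $u^*\in\mathcal N(V,M)$, and let $\mathcal H\subset\mathcal N(V,M)$ be the closure of its time translates in $C^\infty_{\rm loc}$. By Lemmas 2 and 4, $\mathcal H$ is compact and the energy is continuous on it. The energy is therefore constant on $\mathcal H$. By the Krylov–Bogolyubov theorem, $\mathcal H$ carries a probability measure invariant under time translation. Write $\mathbb E$ for its expectation.

By invariance,
$$\mathbb E\,|h(i\partial_t)\mathcal A_{y,\varrho}u(0)|^2=\mathbb E\,\|\chi_T\,h(i\partial_t)\mathcal A_{y,\varrho}u\|_{L^2}^2\le\delta^2 .$$
Let $\delta\to0$ and then $\varrho\to0$, and use continuity in $y$. We obtain $\mathbb E|h(i\partial_t)u(0,y)|^2=0$ for all $y$ and all $h$ in the family.

By Bochner's theorem,
$$\mathbb E\big[u(t,y)\overline{u(0,y)}\big]=\int e^{-i\lambda t}\,d\sigma_y(\lambda)$$
for a positive measure $\sigma_y$. We have just shown that $\int|h|^2d\sigma_y=0$ for each $h$, so $\sigma_y$ is supported in $(-\infty,0]$. Hence
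$$\mathbb E\big[\bar u\,i\partial_tu\big](0,y)=\int\lambda\,d\sigma_y(\lambda)\le0 .$$
Integrate in $y$, which Lemma 4 permits, and use (1):
$$
\mathbb E\int\big(|\nabla u|^2+V|u|^2+|u|^4\big)(0,y)\,dy\le0 .
$$
Since $-\Delta+V\ge0$, it follows that $u=0$ almost surely. Thus $0\in\mathcal H$, so $\mathcal E(u^*)=0$ and $u^*=0$.

This proves that $\mathcal G_M$ is open and dense. Every $H^1$ solution is bounded in $H^1$, so all solutions scatter when $V$ lies in the dense $G_\delta$ set $\bigcap_{M\in\mathbb N}\mathcal G_M$. ∎
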